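\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LE}{G}
\def\K{\mathcal{K}}
\def\F{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\ii{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Davenport's conjecture on successive minima]{Davenport's conjecture on successive minima fails in every dimension $n\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11H06, 11H31, 52C07, 52C17}
\keywords{Successive minima, anomaly, critical determinant, Blichfeldt's principle, Minkowski--Hlawka theorem}

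\begin{abstract}
We disprove Davenport's conjecture that Minkowski's second theorem can be sharpened by the lattice packing density. Known to be true for $n\leq3$, it fails in all higher dimensions, and it does so by an exponential factor. The tool behind the exponential bound is a sparse form of Blichfeldt's principle. It also shows that the smallest lattice packing density of a convex body in $\R^n$ is $4^{-n+o(n)}$, and $2^{-n+o(n)}$ in the centrally symmetric case.
\end{abstract}

\maketitle

\section{Introduction}

We write $\K^n$ for the family of convex bodies in $\R^n$ and $\K^n_0$ for the subfamily of those with $K=-K$. The Euclidean unit ball is $B_n$, and $\kappa_n$ is its volume. For a lattice $\Lambda$ and a bounded set $S$ we put $\LE(S,\Lambda)=\#(S\cap\Lambda)$. The $i$th \emph{successive minimum} $\lambda_i(K,\Lambda)$ of $K\in\K^n_0$ is the least $\lambda>0$ such that $\lambda K$ contains $i$ linearly independent points of $\Lambda$. A lattice is \emph{admissible} for $K$ if it meets $\inter K$ only in the origin. The least determinant of an admissible lattice is denoted by $\Delta(K)$, and lattices attaining it are \emph{critical}. The lattice packing density of $K\in\K^n$ is $\delta(K)=\vol(K)/\Delta(K-K)$. We refer to \cite{Cassels,GL} for the standard facts of the geometry of numbers that we use.

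For $K\in\K^n_0$, Minkowski's first theorem and its extension by Blichfeldt and van der Corput \cite{vdC} give
\begin{equation}\label{eq_vdC}
\vol(K)\leq2^{n-1}\big(\LE(\inter K,\Lambda)+1\big)\det\Lambda.
\end{equation}
Henze \cite{Henze} found an asymptotically sharp inequality in the opposite direction. These bounds are uniform in $K$. For an individual body, the optimal constant in Minkowski's first theorem is $2^n\delta(K)$ rather than $2^n$. This leads to two classical questions. Does the same improvement hold in Minkowski's second theorem? And how large can the improvement be?

The first question goes back to Davenport \cite{Davenport}. \emph{Davenport's conjecture} of 1946 states that
\begin{equation}\label{eq_Dav}
\lambda_1(K,\Lambda)\cdots\lambda_n(K,\Lambda)\vol(K)\leq2^n\delta(K)\det\Lambda
\end{equation}
for all $K\in\K^n_0$ and all lattices $\Lambda$. Equivalently, the \emph{anomaly}
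\[\alpha(K)=\sup_\Lambda\frac{\lambda_1(K,\Lambda)\cdots\lambda_n(K,\Lambda)\,\Delta(K)}{\det\Lambda}\]
is always equal to $1$. Minkowski proved this for ellipsoids and for $n=2$, and Woods \cite{Woods} settled the case $n=3$. Rogers \cite{Rogers49} and Chabauty \cite{Chabauty} showed that $\alpha(K)\leq2^{(n-1)/2}$, a bound that cannot be improved for nonconvex star bodies. To our knowledge, the conjecture has remained open for each $n\geq4$; see \cite[\S18]{GL} and the survey \cite{AH}. We show that Woods' theorem is the last positive case.

\begin{theorem}\label{thm_false}
For every $n\geq4$ there is a polytope $K\in\K^n_0$ with $\alpha(K)>1$. Hence \eqref{eq_Dav} holds for all bodies and lattices in $\R^n$ if and only if $n\leq3$.
\end{theorem}

The polytopes are explicit perturbations of a parallelohedron, and their anomaly is only shown to exceed $1$ slightly. To go further we need good lower bounds on $\Delta(K)$. Blichfeldt's principle \cite{Blichfeldt} says that $\Delta(K)\geq\vol(C)$ as soon as $K$ contains all the translates $C-z$, $z\in C$, of a measurable set $C$. It turns out that polynomially many translates suffice.

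\begin{lemma}\label{lem_sparse}
Let $n$ be large, let $N=n^5$, and let $C\subset\R^n$ be measurable with $0<\vol(C)\leq n^n$. There are $z_1,\dots,z_N\in C$ such that every $K\in\K^n_0$ that contains $C-z_1,\dots,C-z_N$ and satisfies $\frac1nB_n\subseteq K\subseteq n^2B_n$ has
\[\Delta(K)\geq\frac{\vol(C)}{20}.\]
\end{lemma}

This answers the second question on the exponential scale. The Minkowski--Hlawka theorem \cite{Hlawka} gives $\delta(K)\geq2^{-n}$ on $\K^n_0$, and with the Rogers--Shephard inequality \cite{RS} one gets $\delta(K)\geq4^{-n}$ on $\K^n$. The known improvements, such as those of Schmidt \cite{Schmidt} and, for the ball, of Klartag \cite{Klartag}, are polynomial in $n$. Upper bounds such as $\delta(B_n)\leq2^{-0.599n}$ for large $n$ \cite{KL} are exponentially far from these values. For coverings, the order of the worst density was recently determined in \cite{OAI}.

\begin{theorem}\label{thm_MH}
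For every large $n$ there is a $K\in\K^n_0$ with $\delta(K)\leq2^{-n}e^{4\sqrt{n\log n}}$. Moreover, as $n\to\infty$,
\[\inf_{K\in\K^n_0}\delta(K)=2^{-n+o(n)}\qquad\text{and}\qquad\inf_{K\in\K^n}\delta(K)=4^{-n+o(n)}.\]
\end{theorem}

As an application of the same method, we show that \eqref{eq_Dav} cannot be saved by a subexponential factor.

\begin{theorem}\label{thm_exp}
There is an absolute constant $c_0>1$ such that for every $n\geq4$,
\[c_0^n\leq\sup_{K\in\K^n_0}\alpha(K)\leq2^{(n-1)/2}.\]
\end{theorem}

The upper bound here is the one of Rogers and Chabauty. Section \ref{sec_2} contains the construction for Theorem \ref{thm_false}. Lemma \ref{lem_sparse} and Theorem \ref{thm_MH} are proved in Section \ref{sec_3}, and Theorem \ref{thm_exp} in Section \ref{sec_4}.

\section{Proof of Theorem \ref{thm_false}}\label{sec_2}

We tilt the facets of a parallelohedron and add some small facets. These are arranged so that pushing out one pair of facets by a factor $1+\e$ increases the critical determinant by at least about $\frac{16}{15}\e$, in relative terms. Davenport's conjecture would allow only $\e$. The local analysis is modelled on Voronoi's criterion of perfection and eutaxy.

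Let $r=n-3\geq1$. We give $\R^{n+1}$ an orthogonal basis $e_0,\dots,e_3,f_1,\dots,f_r$ with $|e_i|^2=1$ and $|f_j|^2=r$, and we read the indices of the $e_i$ modulo $4$. Coordinates refer to this basis. Let $H$ be the $n$-dimensional space of vectors with coordinate sum zero, and let $\Lambda$ be the lattice of its integer vectors.

A \emph{root} is a difference of two distinct basis vectors. Let $\cN$ be the set of nonzero vectors of $\Lambda$ with coordinates in $\{0,\pm1\}$. For $z,z'\in\cN$ we write $z\preceq z'$ if $z'$ agrees with $z$ on the support of $z$. Then
\begin{equation}\label{eq_tight}
\ip{z}{z'}\leq|z|^2,\quad\text{with equality if and only if }z\preceq z'.
\end{equation}
Put $V=\{x\in H:\ip ux\leq\frac12|u|^2\text{ for all roots }u\}$.

\begin{lemma}\label{lem_tile}
The polytope $V$ is the Voronoi cell of $\Lambda$, and $2V\cap\Lambda=\cN\cup\{0\}$. The only critical lattice of $2V$ is $\Lambda$.
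\end{lemma}

\begin{proof}
Every $z\in\Lambda$ is a sum of roots with pairwise nonnegative inner products. Hence $\ip zx\leq\frac12|z|^2$ on $V$, and $V$ is the Voronoi cell. By \eqref{eq_tight} we have $\cN\subset2V$, and each root defines a facet of $V$. Conversely, for $z\in2V\cap\Lambda$, the root inequality for any positive and any negative coordinate of $z$ forces them to be $1$ and $-1$.

Suppose that the facets of two roots $u,u'$ meet in an $(n-2)$-face. Clearly $u'\neq-u$. If $\ip u{u'}<0$, then $u+u'$ is a root, and a common point of the two facets violates its inequality. If $\ip u{u'}=0$, then $u=a-b$ and $u'=c-d$ for four distinct basis vectors. Every common point then also lies on the facets of $a-d$ and $c-b$, whereas an $(n-2)$-face lies on only two facets. So $\ip u{u'}>0$, and all dihedral angles of $V$ lie in $(\pi/2,\pi)$.

Since $\vol(V)=\det\Lambda$, a critical lattice $\Gamma$ of $2V$ gives a tiling $\Gamma+V$. Let $F$ be the facet of a root $u$. Some other tile has a facet $F'=\gamma-F$, $\gamma\in\Gamma$, that overlaps $F$ in an $(n-1)$-dimensional set. If $F'\ne F$, then $F'\not\subseteq F$, because the two have equal volume. So the relative interior of $F'$ contains a generic point of an $(n-2)$-face of $F$. The angles of the tiles around this point add up to $2\pi$. One of them is $\pi$ and one lies in $(\pi/2,\pi)$. The remainder lies in $(0,\pi/2)$ and cannot be filled. Thus $F=\gamma-F$. As also $F=u-F$, we get $u\in\Gamma$. Hence $\Lambda\subseteq\Gamma$, and the determinants agree.
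\end{proof}

We single out the vectors
\[v=e_0-e_1+e_2-e_3,\qquad w_{ij}=e_i+e_{i+1}-e_{i+2}-f_j,\]
and we put $f=\frac1r\sum_jf_j$. For $\eta\geq0$ we assign to each $z\in\cN$ a normal vector $z^*\in H$, with $(-z)^*=-z^*$, as follows:
\begin{align*}
(e_i-f_j)^*&=e_i-f_j+\eta(e_{i+2}-e_{i+3}),\\
(e_i-e_{i+2})^*&=e_i-e_{i+2}+\eta(e_{i+3}-e_{i+1}),\\
(e_i-e_{i+1})^*&=e_i-e_{i+1}+\eta(f-e_{i+2}),\\
w_{ij}^*&=2e_i+e_{i+1}-3f_j+\eta(-e_i+2e_{i+1}+e_{i+2}-2e_{i+3}),
\end{align*}
and $z^*=z$ in all remaining cases. Let $K_\eta$ be the centrally symmetric polytope of all $x\in H$ with
\begin{equation}\label{eq_K}
\ip{z^*}x\leq\ip{z^*}z\quad\text{for }z\in\cN\setminus\{\pm v\},\qquad\pm\ip vx\leq4(1+\eta^3).
\end{equation}
Thus each $z\in\cN$ has its own inequality. For $\eta=0$, the inequality of $w_{ij}$ is a positive combination of those of $e_i-f_j$ and $e_{i+1}-f_j$. Hence $K_0=2V$, and $K_\eta\to2V$ as $\eta\to0$. In the rest of this section, constants may depend on $n$.

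\begin{lemma}\label{lem_slack}
For small $\eta>0$, each root satisfies all inequalities \eqref{eq_K} other than its own with a slack bounded away from zero. Each of $v$ and $w_{ij}$ satisfies all inequalities other than its own with slack at least $\eta$.
\end{lemma}

\begin{proof}
Let $\eta=0$ and use \eqref{eq_tight}. At a root, only its own inequality is tight. At $z\in\{v,w_{ij}\}$, the tight inequalities are its own and those of the four roots $u\preceq z$. For these roots $\ip{u^*}u=|u|^2$ for all $\eta$, so it suffices to check that $\ip{u^*-u}z=-\eta$.

By cyclic symmetry we may take $i=0$. For $z=w_{0j}$ the roots are $e_0-f_j$, $e_1-f_j$, $e_0-e_2$, $e_1-e_2$, and the corresponding vectors $(u^*-u)/\eta$ are $e_2-e_3$, $e_3-e_0$, $e_3-e_1$, $f-e_3$. For $z=v$ the roots are $e_0-e_1$, $e_2-e_3$, $e_2-e_1$, $e_0-e_3$, and the vectors are $f-e_2$, $f-e_0$, $e_3-f$, $e_1-f$. Each has inner product $-1$ with the respective $z$.
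\end{proof}

Write $a\otimes b$ for the map $x\mapsto\ip bxa$ on $H$, and set
\begin{align*}
U_1&=\frac1r\sum_{i,j}(e_i-f_j)\otimes(e_i-f_j)^*,&U_2&=\sum_{i=0}^1(e_i-e_{i+2})\otimes(e_i-e_{i+2})^*,\\
U_3&=\sum_{i=0}^3(e_i-e_{i+1})\otimes(e_i-e_{i+1})^*,&U_4&=\frac1{r^2}\sum_{j<l}(f_j-f_l)\otimes(f_j-f_l),
\end{align*}
and $W=\frac1r\sum_{i,j}w_{ij}\otimes w_{ij}^*$. Let $I$ be the identity on $H$.

\begin{lemma}\label{lem_id}
For every $\eta$ we have
\begin{align}
5I&=U_1+U_2+U_3+U_4,\label{eq_id1}\\
15I&=W+5U_2+3U_4+4\,v\otimes v.\label{eq_id2}
\end{align}
\end{lemma}

\begin{proof}
The complexification of $H$ is spanned by $p=\sum_ie_i-4f$, by $v$, by $q=e_0+\ii e_1-e_2-\ii e_3$ and its conjugate, and by $H'=\{\sum_jy_jf_j:\sum_jy_j=0\}$. Direct substitution shows that these are eigenvectors of all six maps, with the following eigenvalues.
\[
\begin{array}{c|cccccc}
&U_1&U_2&U_3&U_4&W&v\otimes v\\\hline
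p&5&0&0&0&15&0\\
v&1+2\eta&0&4-2\eta&0&-1&4\\
q&1-\eta+\ii\eta&2-2\ii\eta&2+\eta+\ii\eta&0&5+10\ii\eta&0\\
H'&4&0&0&1&12&0
\end{array}
\]
Both identities can be read off row by row.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_false}]
For small $\eta$, all nonzero points of $K_\eta\cap\Lambda$ belong to $\cN$, and only $\pm v$ can be interior. By \eqref{eq_K},
\[\lambda_1(K_\eta,\Lambda)\geq(1+\eta^3)^{-1},\qquad\lambda_2(K_\eta,\Lambda)\geq1.\]
So it suffices to show that $\Delta(K_\eta)>(1+\eta^3)\det\Lambda$ for all small $\eta>0$.

Suppose that, along a sequence $\eta\to0$, there are admissible lattices of determinant at most $(1+\eta^3)\det\Lambda$. By Mahler's selection theorem, a subsequence converges to a lattice that is admissible for $2V$ and has determinant at most $\det\Lambda$. By Lemma \ref{lem_tile} this lattice is $\Lambda$. Our lattices therefore have the form $(I+T)\Lambda$ with $T\to0$.

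For a root $u$, the point $u+Tu$ is not interior to $K_\eta$. By Lemma \ref{lem_slack}, only the inequality of $u$ can be responsible for this, so
\begin{equation}\label{eq_root}
\ip{u^*}{Tu}\geq0\quad\text{for all roots }u.
\end{equation}
By \eqref{eq_id1}, $\tr T$ is a linear combination of all these numbers with fixed positive coefficients. Hence $\tr T\geq0$ and $\ip{u^*}{Tu}=O(\tr T)$.

Let $S$ be the symmetric part of $T$, and let $\|\cdot\|$ be the Hilbert--Schmidt norm. The values $\ip u{Su}$ on the roots determine $S$, because $\Lambda$ has a basis of roots whose pairwise differences are roots. Therefore $\|S\|=O(\tr T+\eta\|T\|)$. Using $\tr T^2=2\|S\|^2-\|T\|^2$ we obtain
\begin{align*}
\eta^3\geq\log\det(I+T)&=\tr T+\tfrac12\|T\|^2-\|S\|^2+O(\|T\|^3)\\
&=(1+o(1))\big(\tr T+\tfrac12\|T\|^2\big).
\end{align*}
It follows that $\tr T\leq(1+o(1))\eta^3$ and $\|T\|=O(\eta^{3/2})=o(\eta)$.

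Now the second part of Lemma \ref{lem_slack} applies to the points $w_{ij}+Tw_{ij}$ and $v+Tv$. It gives $\ip{w_{ij}^*}{Tw_{ij}}\geq0$ and $\ip v{Tv}\geq4\eta^3$. Together with \eqref{eq_root} and \eqref{eq_id2} this yields
\[15\tr T\geq4\ip v{Tv}\geq16\eta^3,\]
which contradicts the upper bound on $\tr T$.
\end{proof}

\section{Proofs of Lemma \ref{lem_sparse} and Theorem \ref{thm_MH}}\label{sec_3}

From now on $n$ is large and $N=n^5$. We combine a random construction with a union bound over a net, as in Gluskin's work on random polytopes \cite{Gluskin}.

\begin{lemma}\label{lem_net}
For $0<D\leq n^n$ there is a family $\F(D)$ of at most $e^{4n^4}$ lattices of determinant at most $D$ with the following property. If $K\in\K^n_0$ satisfies $\frac1nB_n\subseteq K\subseteq n^2B_n$ and contains a nonzero point of each lattice in $\F(D)$, then $\Delta(K)\geq D/10$.
\end{lemma}

\begin{proof}
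Take all lattices of determinant at most $D$ having a basis whose entries are integer multiples of $e^{-2n^2}$ of absolute value at most $e^{n^2}$. There are at most $e^{4n^4}$ of them.

Suppose that $\Delta(K)<D/10$, and let $\Gamma$ be $1+\frac1n$ times a critical lattice. Then $\det\Gamma<D/2$, and the nonzero vectors of $\Gamma$ have length at least $1/n$. A reduced basis satisfies $\prod_i|b_i|\leq2^{n^2}\det\Gamma$. So $|b_i|\leq\frac12e^{n^2}$, and the dual basis vectors have length at most $n2^{n^2}$. Rounding the $b_i$ gives a lattice $A\Gamma\in\F(D)$ with $\|A-I\|\leq e^{-n^2}$. Since $A^{-1}K\subseteq\inter(1+\frac1n)K$, this lattice has no nonzero point in $K$.
\end{proof}

We use Blichfeldt's principle in the following form. For a bounded measurable set $C$ and a lattice $\Gamma$,
\begin{equation}\label{eq_Bl}
\vol\{z\in C:\LE(C-z,\Gamma)\leq m\}\leq m\det\Gamma.
\end{equation}
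Indeed, the set on the left meets each coset of $\Gamma$ in at most $m$ points.

\begin{proof}[Proof of Lemma \ref{lem_sparse}]
We may assume that $C$ is bounded, since otherwise no $K$ qualifies. Let $D=\vol(C)/2$, and choose the $z_i$ independently and uniformly in $C$. For $\Gamma\in\F(D)$, inequality \eqref{eq_Bl} with $m=1$ shows that $C-z_i$ contains a nonzero point of $\Gamma$ with probability at least $1/2$. As $2^{-N}e^{4n^4}<1$, there is a choice for which every $\Gamma\in\F(D)$ has a nonzero point in some $C-z_i$. Now apply Lemma \ref{lem_net}.
\end{proof}

We write $Z=\conv\{\pm z_1,\dots,\pm z_N\}$. If $Z\subseteq\rho B_n$, then Maurey's empirical method \cite{Pisier} gives a finite set $Z'$ with
\begin{equation}\label{eq_Maurey}
\#Z'=e^{o(n)},\qquad Z\subseteq Z'+\rho n^{-1/4}B_n.
\end{equation}
To see this, take all averages of $j=\lceil\sqrt n\rceil$ of the points $\pm z_i$. For $z\in Z$, the average of $j$ independent such points with mean $z$ has expected squared distance at most $\rho^2/j$ from $z$.

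\begin{proof}[Proof of Theorem \ref{thm_MH}]
Apply Lemma \ref{lem_sparse} to $C=B_n$ and let $K=B_n+Z$. Then $\Delta(K)\geq\kappa_n/20$. For $u$ uniform on the unit sphere, the mean of $e^{s\ip u{z_i}}$ is at most $e^{s^2/(2n)}$. So the mean of $\max_i|\ip u{z_i}|$ is at most $\sqrt{2\log(2N)/n}$, and Urysohn's inequality gives $\vol(K)\leq\kappa_n\exp\sqrt{2n\log(2N)}$. For large $n$ we get
\begin{equation}\label{eq_MH}
2^n\delta(K)=\frac{\vol(K)}{\Delta(K)}\leq e^{4\sqrt{n\log n}}.
\end{equation}

For the general case, let $x^+$ and $x^-$ be the positive and negative parts of $x\in\R^n$, and put
\[C=\big\{x:\big|\|x^+\|_1-n\big|\leq n^{2/3},\ \big|\|x^-\|_1-n\big|\leq n^{2/3},\ |x|^2\leq9n\big\}.\]
Under the probability density $4^{-n}e^{-\|x\|_1/2}$, the quantities $x_i^\pm$ have mean $1$ and $x_i^2$ has mean $8$. By Chebyshev's inequality, $C$ has measure $1-o(1)$. On $C$ the density equals $(4e)^{-n}e^{o(n)}$, so $\vol(C)=(4e)^ne^{o(n)}$.

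Apply Lemma \ref{lem_sparse} to $C$. Let $\Sigma=\{x\geq0:\|x\|_1\leq n+n^{2/3}\}$ and $K=\Sigma+Z$. Then $C+Z\subseteq K-K$ and $B_n\subseteq K-K\subseteq n^2B_n$, whence $\Delta(K-K)\geq\vol(C)/20$. By \eqref{eq_Maurey}, $K$ is covered by $e^{o(n)}$ translates of
\[\{x:\|x^+\|_1\leq(1+\beta)n,\ \|x^-\|_1\leq\beta n\},\qquad\beta=4n^{-1/4}.\]
On this set, the function $\exp(-\|x^+\|_1-\|x^-\|_1/\sqrt\beta)$ is at least $e^{-n-o(n)}$, while its total integral is $(1+\sqrt\beta)^n$. Hence $\vol(K)\leq e^{n+o(n)}$ and $\delta(K)\leq4^{-n+o(n)}$. The matching lower bounds were recalled in the introduction.
\end{proof}

For the symmetric body just constructed, the exponential factor disappears from \eqref{eq_vdC} altogether.

\begin{corollary}
For every large $n$ there is a $K\in\K^n_0$ such that for all lattices $\Lambda$,
\[\vol(K)\leq2e^{4\sqrt{n\log n}}\LE(\inter K,\Lambda)\det\Lambda.\]
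\end{corollary}

\begin{proof}
Let $g=\LE(\inter K,\Lambda)$ and choose a prime $p$ with $g<p\leq2g$. No nonzero point of $p\Lambda$ lies in $\inter K$, as it would give more than $g$ lattice points there. So a random homomorphism $\Lambda\to\Z/p\Z$ vanishes at each nonzero point of $\inter K\cap\Lambda$ with probability $1/p$, and some kernel is admissible. Thus $\Delta(K)\leq2g\det\Lambda$, and \eqref{eq_MH} applies.
\end{proof}

\section{An application: exponentially large anomaly}\label{sec_4}

We start from a body of the form $Z+RB_n$ and a random lattice $X$ with a dense sublattice $M$. The points of $X\setminus M$ are cut off by randomly tilted hyperplanes. A lattice of small determinant can avoid the resulting body only by following $X$ closely. It then has a point near $M$, and we keep such points inside the body at a small cost in the first successive minima.

Let $\theta=10^{-4}$, let $\tau>0$ be a sufficiently small absolute constant, and let $n\to\infty$. Put
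\[k=\lceil\tau n\rceil,\quad r=\sqrt{k/n},\quad\e=\tau^{3/2},\quad R=1+3\e,\quad t=20\sqrt\e/\theta.\]
The letter $c$ denotes positive constants that do not depend on $\tau$ or $n$. Since $\e/\tau$ is small, $e^{O(\e n)-ck}\to0$. We split $\R^n=E\oplus F$ orthogonally with $\dim E=k$, write $x=x_E+x_F$, and regard $B_k$ as the unit ball of $E$. We denote by $\gamma_s$ the centered Gaussian density with covariance $\frac snI$ on $\R^n$, $E$ or $F$.

Let $M\subset E$ and $L\subset F$ be independent Haar-random lattices with
\[\det M=(1.2\,r^2)^{k/2}\kappa_k,\qquad\det L=\kappa_n/\det M.\]
Let $\phi:L\to E/M$ be a uniformly random homomorphism, and put
\[X=\{x:x_F\in L,\ x_E+M=\phi(x_F)\}.\]
Then $X\cap E=M$ and $\det X=\kappa_n$.

We recall the mean value formulas of Siegel \cite{Siegel} and Rogers \cite{Rogers55} for a Haar-random lattice of determinant $d$ in $\R^l$, $l\geq3$, and measurable $g\geq0$. The mean of $\sum_{a\neq0}g(a)$ is $d^{-1}\int g$, and the imprimitive vectors contribute the fraction $1-1/\zeta(l)\leq2^{1-l}$ of it. The mean of $\sum g(a,b)$ over linearly independent pairs is $d^{-2}\iint g$. Conditionally on $M$, the same formulas hold for sums over $X\setminus M$, with $d=\kappa_n$ and $l=n-k$, when primitivity and independence refer to the $F$-components. This is because $\phi$ takes independent uniform values at linearly independent vectors.

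Independently of $X$, choose $z_1,\dots,z_N$ independently and uniformly in $RB_n$, and let $Z=\conv\{\pm z_i\}$. Let $\nu(x)$ be the difference between $x$ and its nearest point in $Z$. A \emph{contact} is a point $x\in X\setminus M$ with $|\nu(x)|\leq R$. Finally, let $V\subset E$ now be the Voronoi cell of $M$, and put
\[C=\{y\in RB_n:y_E\in V\},\qquad M_0=\{a\in M\cap2V:0<|a|\leq2.1\,r\}.\]

\begin{lemma}\label{lem_X}
With probability $1-o(1)$ the following hold.
\begin{enumerate}
\item[(i)] $rB_k\subseteq2V$ and $\vol(C)\geq\frac12R^n\kappa_n$.
\item[(ii)] Every contact has $|\nu(x)|\geq1-\e$, and distinct contacts satisfy $|\nu(x)-\nu(x')|>\frac1{10}$.
\item[(iii)] If $Y\subseteq X\setminus M$ and $(Y-Y)\cap M_0=\emptyset$, then $\kappa_n\sum_{x\in Y}\gamma_2(x)\leq e^{-ck}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y$ uniform in $B_n$, the variables $|y_E|^2$ and $1-|y_F|^2$ have beta distributions with mean $(1+o(1))r^2$. By the usual Chernoff bound, each exceeds $1.05\,r^2$ with probability at most $e^{-ck}$. Also, a given ball of radius $1.05\,r$ in $E$ has volume $(1.05^2/1.2)^{k/2}\det M\leq e^{-ck}\det M$.

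(i) The expected number of nonzero points of $M$ in $rB_k$ is $1.2^{-k/2}$, which gives the first claim. All but a fraction $e^{-ck}$ of the points $y\in RB_n$ have $|y_E|\leq1.05\,r$. For such a point, $y_E\notin V$ requires a nonzero point of $M$ within distance $1.05\,r$ of $y_E$, which has probability at most $e^{-ck}$. Markov's inequality gives the second claim.

(ii) Condition on $Z$, take $Z'$ from \eqref{eq_Maurey}, and let $B^+=(1+4\e)B_n$. Every contact has the form $z+y$ with $z\in Z'$, $y\in B^+$ and $|y-\nu(x)|=o(1)$. Let $B'$ be the union of those fibers of $B^+$ parallel to $E$ whose squared radius is at most $1.1\,r^2$. Then $\vol(B^+\setminus B')\leq e^{-ck}\vol(B^+)$. The mean value formulas bound the expected numbers of the following objects:
\begin{itemize}
\item contacts with $|\nu(x)|<1-\e$, by $e^{o(n)}(1-\e)^n$;
\item contacts with imprimitive $x_F$, by $e^{5\e n}2^{1-(n-k)}$;
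\item contacts outside $Z'+B'$, by $e^{5\e n-ck}$;
\item pairs $x\neq x'$ in $(X\setminus M)\cap(Z'+B')$ with $x_F=x_F'$, by $e^{5\e n}(1.1/1.2)^{k/2}$;
\item pairs of contacts with linearly independent $x_F,x_F'$ and with $|\nu(x)-\nu(x')|\leq\frac1{10}$, by $e^{5\e n}5^{-n}$.
\end{itemize}
For the fourth bound, write $x'=x+a$ and average first over $X$ given $M$, then over $M$. All five bounds tend to zero, so with probability $1-o(1)$ there are no such objects. In that case two distinct contacts with dependent $F$-components satisfy $x'=-x$, and then $|\nu(x)-\nu(x')|\geq2(1-\e)$.

(iii) Put $\sigma=\det M\sum_{a\in M\setminus M_0}\gamma_4(a)$. We claim that $\sigma$ has mean at most $e^{-ck}$. Since $\kappa_k\leq(2\pi e/k)^{k/2}$, the term $a=0$ is at most $(0.3e)^{k/2}$, and $0.3e<1$. The terms with $|a|>2.1\,r$ contribute the Gaussian tail $\int_{|a|>2.1r}\gamma_4\leq e^{-ck}$ on average. The imprimitive vectors contribute at most $2^{1-k}$. Each remaining $a$ is primitive and lies outside $2V$. So there is a $b\in M$, linearly independent of $a$, with $|b-a/2|<|a|/2\leq1.05\,r$. By Rogers' formula these terms contribute at most $e^{-ck}$. This proves the claim.

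The function
\[\Phi(p)=\sum_{b\in M}\ \sum_{a\in M\setminus M_0}\gamma_2(p+b)\gamma_2(p+b+a)\]
on $E/M$ has average $\sigma/(\det M)^2$. For $Y$ as in (iii) and $q\in L$, the square of the sum of $\gamma_2(x_E)$ over all $x\in Y$ with $x_F=q$ is at most $\Phi(\phi(q))$. Hence
\[\kappa_n\sum_{x\in Y}\gamma_2(x)\leq\kappa_n\sum_{q\in L\setminus\{0\}}\gamma_2(q)\sqrt{\Phi(\phi(q))}.\]
The right side does not depend on $Y$. By Siegel's formula and Jensen's inequality, its mean given $M$ is at most $\sqrt\sigma$. Another use of Jensen's inequality, followed by Markov's, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_exp}]
By Theorem \ref{thm_false} it suffices to treat large $n$. Put
\[K_*=\{p\in\tfrac12B_n:p_E\in2(1+t)V\},\]
and let $\F'$ consist of those lattices in $\F(e^{\e n}\kappa_n)$ that have no nonzero point in $K_*$. For $\Gamma\in\F'$, let $Y_\Gamma$ be the set of all $x\in X\setminus M$ for which some $v\in\Gamma$ satisfies
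\[|v-x|\leq\tfrac1{10}\qquad\text{and}\qquad|v_E-x_E|\leq tr/2.\]

\smallskip\noindent\emph{Step 1: Choosing $X$ and $Z$.}
Suppose that $X$ satisfies (i) and (iii), and let $\Gamma\in\F'$. If $x,x'\in Y_\Gamma$ had $x-x'=a\in M_0$, then the corresponding $v,v'\in\Gamma$ would satisfy
\[|v-v'|\leq2.1\,r+\tfrac15\leq\tfrac12,\qquad(v-v')_E\in a+trB_k\subseteq2(1+t)V.\]
As $|a|\geq r>tr$, the vector $v-v'$ would be a nonzero point of $\Gamma\cap K_*$. This is excluded, so (iii) applies to $Y_\Gamma$.

Let $R_1=\sqrt{1+t^2}\geq R$. By Stirling's formula, the indicator function of $R_1B_n$ is at most $e^{t^2n}\kappa_n\gamma_1$. Since $\gamma_1*\gamma_1=\gamma_2$, the probability that $R_1B_n-z_i$ meets $Y_\Gamma$ is at most
\[e^{2t^2n}\kappa_n\sum_{x\in Y_\Gamma}\gamma_2(x)\leq e^{O(\e n)-ck}=o(1).\]
Moreover, $(e^{\e n}+1)\det\Gamma=o(R^n\kappa_n)$. So by (i) and \eqref{eq_Bl}, each $z_i$ has, with probability at least $1/3$, all of the properties
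\begin{equation}\label{eq_good}
z_i\in C,\qquad\LE(C-z_i,\Gamma)>e^{\e n}+1,\qquad(R_1B_n-z_i)\cap Y_\Gamma=\emptyset.
\end{equation}
Since $(2/3)^Ne^{4n^4}\to0$, we can fix $X$ and $Z$ such that (i)--(iii) hold and every $\Gamma\in\F'$ has an index $i$ with \eqref{eq_good}.

\smallskip\noindent\emph{Step 2: The body.}
For each pair $\pm x$ of contacts choose independently a random unit vector $g_x=-g_{-x}$. With probability $1/2$ it is uniform on the unit sphere of $\R^n$, and otherwise it is uniform on the unit sphere of $E$. Let $K$ be the set of all $p\in Z+RB_n$ with $p_E\in2(1+t)V$ and
\begin{equation}\label{eq_cut}
\ip{\nu(x)+\theta g_x}{p-x}\leq0\quad\text{for all contacts }x.
\end{equation}
Let $p=z+y$ with $z\in Z$ and $|y|\leq R$, and let $x$ be a contact. As $x-\nu(x)$ is the point of $Z$ nearest to $x$, and by (ii),
\begin{equation}\label{eq_cap}
\ip{\nu(x)}{p-x}\leq\ip{\nu(x)}{y-\nu(x)}\leq5\e-\tfrac12|y-\nu(x)|^2.
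\end{equation}
Also $|p-x|\leq5$, and $5\e+5\theta<1/800$. Hence $p$ satisfies the inequality \eqref{eq_cut} of $x$ whenever $|y-\nu(x)|>1/20$. By (ii), for given $y$ this leaves at most one contact to be checked.

Taking $z=0$ we see that $K\supseteq K_*\supseteq rB_n$. So $K\in\K^n_0$, and $K\subseteq3B_n$. No point of $X\setminus M$ is interior to $K$, and no nonzero point of $M$ is interior to $2V$. Therefore $\lambda_1(K,X)\geq(1+t)^{-1}$ and $\lambda_{k+1}(K,X)\geq1$. Since $t\tau=20\theta^{-1}\tau^{7/4}\leq\e/4$ for small $\tau$, we obtain
\begin{equation}\label{eq_minima}
\lambda_1(K,X)\cdots\lambda_n(K,X)\geq e^{-tk}\geq e^{-\e n/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: The critical determinant.}
Fix $\Gamma\in\F'$ and an index $i$ with \eqref{eq_good}. There are more than $e^{\e n}$ nonzero points $v=y-z_i\in\Gamma$ with $y\in C$. They lie in $Z+RB_n$ and have $v_E\in2V$. If for one of them there is no contact with $|y-\nu(x)|\leq1/20$, then $v\in K$. Otherwise each of them has exactly one such contact $x$. These contacts are distinct, since two points with the same contact would differ by a nonzero element of $K_*$.

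We claim that each such $v$ lies in $K$ with probability at least $\frac12e^{-\e n/4}$. Put $h=v-x$. Then $v\in K$ if and only if $\ip{\nu(x)}h+\theta\ip{g_x}h\leq0$. If $\ip{\nu(x)}h\leq0$, this has probability at least $1/2$. So let $\ip{\nu(x)}h>0$. By \eqref{eq_cap}, we have $\ip{\nu(x)}h\leq5\e$ and $|y-\nu(x)|\leq\sqrt{10\e}$. In particular $\ip yh\geq-\sqrt{10\e}\,|h|$. If $|h|\leq t/2$, then
\[|x+z_i|^2=|y-h|^2\leq R^2+\sqrt{10\e}\,t+t^2/4\leq R_1^2,\]
and \eqref{eq_good} gives $x\notin Y_\Gamma$. As $t/2\leq1/10$, this forces $|h_E|>tr/2$. Thus in any case
\[|h|>t/2\qquad\text{or}\qquad|h_E|>tr/2.\]
For fixed $s\in(0,\frac12]$, the cap $\{g:\ip gu\geq s\}$ of the unit sphere in $\R^l$, where $|u|=1$, has measure $(1-s^2)^{l/2+o(l)}\geq e^{-ls^2}$ for large $l$. This holds uniformly for $s$ in compact subintervals. We use it with $(l,s)=(n,\sqrt\e/2)$ in the first case and with $(l,s)=(k,\sqrt\e/(2r))$ in the second. In both cases $ls^2=\e n/4$, and we get $\theta\ip{g_x}h\leq-5\e$ with probability at least $\frac12e^{-\e n/4}$. This proves the claim.

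At least $e^{\e n}/2$ of these events depend on different pairs $\pm x$ and are thus independent. So $K$ contains no nonzero point of $\Gamma$ with probability at most $\exp(-\frac14e^{3\e n/4})$. By the union bound, there is a choice of the $g_x$ for which $K$ contains a nonzero point of every $\Gamma\in\F'$. Since $K\supseteq K_*$, the same holds for all of $\F(e^{\e n}\kappa_n)$. Lemma \ref{lem_net} gives $\Delta(K)\geq\frac1{10}e^{\e n}\det X$, and with \eqref{eq_minima} we conclude that
\[\alpha(K)\geq\tfrac1{10}e^{\e n/2}.\qedhere\]
\end{proof}

\begin{remark}
The constant $c_0$ obtained here is very close to $1$. We do not know whether the base $\sqrt2$ in the bound of Rogers and Chabauty is optimal for convex bodies.
\end{remark}

\end{document}
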